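\documentclass{amsart}
\usepackage{amsmath,amssymb,parskip,enumerate}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{rem}[theo]{Remark}
\newenvironment{rema}{\begin{rem}\rm }{\hfill $\blacktriangleleft$\end{rem}}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\tb}{\mathrm{tb}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cP}{\mathcal P}
\newcommand{\co}{\colon\thinspace}

\begin{document}

\title[Hamiltonian loops on symplectically aspherical 4--manifolds]{Non-contractible Hamiltonian loops on symplectically aspherical 4--manifolds}
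\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 53D35; Secondary 53D45, 57S05, 57K43}
\keywords{Hamiltonian loops, Seidel morphism, symplectically aspherical manifolds, Hofer geometry, Stein surfaces}

\begin{abstract}
We construct a closed symplectically aspherical 4--manifold whose Hamiltonian group is not simply connected. It is a K\"ahler surface of general type, and the kernel of its Seidel morphism contains a free abelian group of infinite rank. The loops in this group are contractible among diffeomorphisms and can be made arbitrarily short in Hofer's metric. They come from moving a torus of square $-1$ through a Borromean configuration in a Stein surface.
\end{abstract}

\maketitle

\section{Introduction}

This work is motivated by the search for non-contractible Hamiltonian loops on manifolds which contain no symplectic sphere. For a closed symplectic manifold $(M,\omega)$, the standard tool for detecting such loops is Seidel's morphism \cite{Seidel97,LMP}
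\[
\mathcal S \co \pi_1(\Ham(M,\omega)) \longrightarrow QH_*(M,\omega)^\times ,
\]
which counts holomorphic sections of Hamiltonian fibrations over $S^2$. It is trivial when $M$ is \emph{symplectically aspherical}, that is, when $[\omega]$ and $c_1(M)$ vanish on $\pi_2(M)$. Anjos and Leclercq \cite{AL} found non-trivial elements of $\ker\mathcal S$ on blow-ups of $S^2\times S^2$. They pointed out that symplectically aspherical manifolds would be the natural place to look for more, except that they knew of no non-contractible loop there.

We provide such loops in dimension four. This is the lowest possible dimension, since the Hamiltonian group of a surface of positive genus is contractible. To our knowledge, the non-contractible Hamiltonian loops found so far on closed 4--manifolds all live on rational or ruled surfaces \cite{Gromov,AbreuMcDuff,AP} or on blow-ups \cite{Kedra,McDuff08}. For the basic Stein surfaces, such as $\C^2$, $T^*S^2$ and the $A_n$ Milnor fibers, the compactly supported symplectomorphism group has contractible components \cite{Gromov,Seidel98,Evans}. The loops of Dimitroglou Rizell and Evans \cite{DRE} on Stein manifolds come from exotic spheres and require high dimensions.

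\subsection*{First try: Curves of negative square}

Kronheimer \cite{Kronheimer} observed that a complex curve of negative square can be deformed away, after which its area can be brought down to zero. The unit sphere of the deformation space then parametrizes cohomologous symplectic forms. This idea has been developed in many directions, see e.g.\ \cite{AbreuMcDuff,Buse,Smirnov,Du}. However, these spheres are odd-dimensional, so they contribute to the \emph{even} homotopy groups of the symplectomorphism group. For a torus of square $-1$ one gets a circle of forms, and the resulting mapping class is the elliptic twist of Shevchishin and Smirnov \cite{SS}.

A Hamiltonian loop corresponds to a 2--sphere of forms. We thus need one more parameter, and we get it by moving the torus along a loop. Two difficulties remain. The first is to find an interesting loop of tori in a manifold without symplectic spheres. The second is that a non-contractible sphere of forms might come from a sphere of diffeomorphisms, in which case the Hamiltonian loop is trivial.

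\subsection*{Second try: Borromean rings}

We solve the first difficulty by attaching handles along Legendrian Borromean rings. This produces a torus and two Lagrangian spheres, any two of which can be made disjoint. Playing the Dehn twists along the spheres against each other moves the torus along a loop with non-zero Hopf invariant. The second difficulty is solved by asphericity itself: it forces counts of holomorphic tori in families over $S^3$ to vanish (Proposition \ref{prop:vanishing}).

To state the result, recall from \cite[Section 7.3]{Polterovich} that the \emph{Hofer norm} of a class $\theta\in\pi_1(\Ham(M,\omega))$ is the infimum of $\int_0^1(\max H_t-\min H_t)\,dt$ over all Hamiltonians generating a loop in $\theta$.

\begin{theo}\label{theo:main}
There is a smooth complex projective surface $M$ with a K\"ahler form $\omega$ such that $(M,\omega)$ is symplectically aspherical and $\pi_1(\Ham(M,\omega))$ contains a free abelian group $G$ of infinite rank. Every element of $G$ is trivial in $\pi_1(\Diff(M))$ and has Hofer norm zero.
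\end{theo}

In particular, the kernel of Seidel's morphism of a 4--manifold can have infinite rank, and Hofer's pseudo-metric on the universal cover of $\Ham(M,\omega)$ can be degenerate in dimension four. The surface $M$ has ample canonical bundle, so it is minimal and of general type. All the loops are supported in one Weinstein domain $X\subset M$. Hence the compactly supported symplectomorphism group of a Stein surface can also have a fundamental group of infinite rank.

The same proof shows that these loops survive in some products, which gives examples in every even dimension at least four.

\begin{theo}\label{theo:products}
Let $(N,\omega_N)$ be a product of closed symplectic surfaces of genus at least $2$. Then $G$ injects in $\pi_1(\Ham(M\times N,\omega\oplus\omega_N))$.
\end{theo}

\subsection*{Discussion on the scope of the method}

Since all spheres in $M$ have zero area, our moduli spaces are compact and consist of maps from a smooth torus. No virtual technique is needed. On the other hand, the Hopf invariant requires $\pi_2(M)\neq0$, and our torus has non-zero Chern number. The argument therefore says nothing about manifolds with contractible universal cover, such as $T^4$.

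\section{Background and user manual for Sections \ref{sec:stein}, \ref{sec:projective} and \ref{sec:sphere}}\label{sec:background}

In Section \ref{sec:stein} we build the Weinstein domain $X$ and the loop of tori. In Section \ref{sec:projective} we embed $X$ in a symplectically aspherical surface, and in Section \ref{sec:sphere} we prove the theorems. Here we describe the four tools involved. Homology and cohomology have real coefficients unless stated otherwise. Paths are constant near their endpoints, so that concatenations are smooth.

\textbf{A. Loops from spheres of forms.} Our Hamiltonian loops are obtained from 2--spheres of symplectic forms by Moser's argument.

\textit{Background for A.} Let $(X,\omega)$ be a 4--dimensional Weinstein domain. Let $\cP(X)$ be the space of 1--forms $\mu$, compactly supported in the interior of $X$, such that $\omega+d\mu$ is symplectic. Represent a class $\sigma\in\pi_2(\cP(X),0)$ by a family $\mu_x$, $x\in[0,1]^2$, which vanishes on the boundary of the square. Moser's argument along the first coordinate gives compactly supported diffeomorphisms $\chi_x$ with $\chi_x^*(\omega+d\mu_x)=\omega$. They are the identity on three sides of the square, and form a loop of symplectomorphisms on the fourth. This loop is generated by a compactly supported Hamiltonian, because $H^1_c(\mathrm{int}\,X)\simeq H_3(X)=0$. If $X$ is a subdomain of a closed symplectic 4--manifold $(M,\omega)$, we get a morphism
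\[
\partial\co\pi_2(\cP(X),0)\longrightarrow\pi_1(\Ham(M,\omega)).
\]

\begin{lemm}\label{lemm:moser}
Let $\sigma$ be represented by $(\mu_b)_{b\in S^2}$, and let $(N,\omega_N)$ be a closed symplectic manifold, possibly a point.
\begin{enumerate}[(i)]
\item The class $\partial\sigma$ is trivial in $\pi_1(\Diff(M))$ and has Hofer norm zero.
\item If $\partial\sigma$ becomes trivial in $\pi_1(\Ham(M\times N))$, there is a family $(\chi_b)_{b\in S^2}$ in $\Diff_0(M\times N)$ such that $\chi_b^*((\omega+d\mu_b)\oplus\omega_N)=\omega\oplus\omega_N$.
\end{enumerate}
\end{lemm}

\begin{proof}
The family $\chi_x$ contracts the loop in $\Diff(M)$. Conjugating the loop by the Liouville flow $\ell_{-r}$ of $X$, for $r\ge0$, does not change its class and replaces its Hamiltonian $H$ by $e^{-r}H\circ\ell_r$. This proves (i). For (ii), use a contraction of the loop to compose $\chi_x\times\mathrm{id}$ on the right with symplectomorphisms, so that it becomes the identity on the whole boundary of the square.
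\end{proof}

\textbf{B. The torus of square $-1$.} We need a disc of almost complex structures in which a holomorphic torus exists only at the center. The model below is the one behind \cite{Kronheimer,SS}; see also \cite{BdO}.

\textit{Background for B.} Let $E=\C/(\Z+\tau_0\Z)$, and let $L\to E$ be a holomorphic line bundle of degree $-1$. Choose a Hermitian metric whose curvature $\Theta$ is negative, so that $\kappa=-i\Theta$ is an area form. We also write $\kappa$ for its pull-back to $L$, and $E$ for the zero section. Let $\beta$ be a harmonic $L$--valued $(0,1)$--form spanning $H^1(E,L)\simeq\C$. For $s\in\C$, let $I_s$ be the complex structure which makes $L$ an affine line bundle over $E$ whose local holomorphic sections are the solutions of
\begin{equation}\label{eq:affine}
\bar\partial w=s\beta .
\end{equation}
Let $Z=\{|w|\le1\}\subset L$, and let $D\subset\C$ be the closed unit disc.

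\begin{lemm}\label{lemm:model}
For a suitable normalization of $\beta$, there are almost complex structures $J_s$ and forms $\omega_s=d\lambda_s$ on $Z$, for $s\in D$, with the following properties.
\begin{enumerate}[(i)]
\item Near $E$ we have $J_s=I_s$. Near $\partial Z$, the pair $(J_s,\lambda_s)$ does not depend on $s$.
\item For $v\neq 0$ we have $\omega_s(v,J_sv)\ge0$, with equality exactly when $s=0$ and $v$ is tangent to $E$.
\item $(Z,\lambda_1)$ is a Liouville domain, and $\lambda_1|_{\partial Z}$ is a multiple of the connection form.
\end{enumerate}
\end{lemm}

\begin{proof}
Choose a function $u$ on $E$ such that $i\bar\beta\wedge\beta+i\partial\bar\partial u=c\kappa$ for a constant $c>0$. With respect to $I_s$, the tautological section $w$ satisfies $\nabla''w=s\beta$. Since $\beta$ is harmonic we have $\nabla'\beta=0$, and therefore
\[
i\partial\bar\partial\big(|w|^2+|s|^2u\big)=i\,\nabla'w\wedge\overline{\nabla'w}+\big(|w|^2+c|s|^2\big)\kappa .
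\]
This form satisfies (ii). Let $\tilde\lambda_s$ be its usual primitive $\frac i2(\bar\partial-\partial)(|w|^2+|s|^2u)$. Let $\chi$ be a function of $|w|$ equal to $1$ for $|w|\le\frac12$ and to $0$ near $\partial Z$. Set $\lambda_s=\tilde\lambda_0+\chi(\tilde\lambda_s-\tilde\lambda_0)$, and let $J_s$ coincide at each point with $I_{\chi s}$. On $\{\frac12\le|w|\le1\}$ the form $\omega_0$ tames $J_0$, so $\omega_s$ tames $J_s$ there when $s$ is small. Rescale $\beta$ so that this holds for all $s\in D$.
\end{proof}

\textbf{C. The Hopf invariant.} This is the invariant which will measure our loop of tori.

\textit{Background for C.} Let $T=\R^2/\Z^2$. For $\tau$ in the upper half-plane $\HH$, let $j_\tau$ be the complex structure on $T$ with coordinate $x+\tau y$. We identify $(T,j_{\tau_0})$ with $E$.

Let $S_1,S_2$ be disjoint oriented embedded spheres in an oriented 4--manifold $M$, and let $\beta_1,\beta_2$ be Thom forms for them with disjoint supports. Let $\cF$ be a component of $\Map(T,M)$ whose elements are injective on $H_1$ and have zero intersection number with $S_1$ and $S_2$. We view loops in $\cF$ as maps $\gamma\co T\times S^1\to M$.

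\begin{lemm}\label{lemm:hopf}
For every loop $\gamma$ in $\cF$, the forms $\gamma^*\beta_1$ and $\gamma^*\beta_2$ are exact. The formula
\[
h(\gamma)=\int_{T\times S^1}a\wedge\gamma^*\beta_2,\qquad da=\gamma^*\beta_1 ,
\]
defines a class $h\in H^1(\cF)$, which vanishes on loops obtained by translating the domain $T$.
\end{lemm}

\begin{proof}
Make $\gamma$ transverse to $S_i$. The class of $\gamma^*\beta_i$ is dual to the link $K=\gamma^{-1}(S_i)$. The degree of $K$ over $S^1$ is the intersection number of the torus with $S_i$, so $[K]\in H_1(T)$. Moreover $[K]$ dies in $H_1(M)$, because $S_i$ is simply connected. Hence $[K]=0$, and $h(\gamma)$ is defined and independent of $a$.

Let $\Sigma$ be a compact connected oriented surface with non-empty boundary, and let $F\co T\times\Sigma\to M$ be a family in $\cF$. Then $F^*\beta_1$ is exact, since $H_2(T\times\Sigma)$ is generated by classes carried by products of $T$ with loops. By Stokes' theorem, the sum of the values of $h$ on $\partial\Sigma$ is $\pm\int F^*(\beta_1\wedge\beta_2)=0$. So $h$ is a morphism on $H_1(\cF)$. For a loop of translations, the integrand can be taken to be the pull-back of a 3--form on $T$, which is zero.
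\end{proof}

\textbf{D. Counting tori.} Finally, we evaluate $h$ on a moduli space of holomorphic tori.

\textit{Background for D. (see \cite{CMS,MS}).} Consider a Fredholm section of a Hilbert bundle over a Hilbert manifold $\mathcal B$, with oriented determinant line and compact zero set $\cM$. A small generic perturbation has as its zero set a closed oriented manifold, whose class we denote by $[\cM]\in H_*(\mathcal B)$. This class is invariant under homotopies of sections whose total zero set is compact. If $\cM$ is a manifold whose tangent spaces are the kernels of the linearization, then $[\cM]$ is dual in $\cM$ to the Euler class of the bundle of cokernels. We apply this to Cauchy--Riemann equations on $T$ with finitely many parameters. We use Sobolev completions of the mapping spaces and the standard orientation of the determinant lines.

\section{A Borromean Stein surface}\label{sec:stein}

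The goal of this section is the following.

\begin{prop}\label{prop:stein}
There are a 4--dimensional Weinstein domain $(X,\omega)$, a symplectic embedding $e\co(Z,\omega_1)\to\mathrm{int}\,X$, and disjoint Lagrangian spheres $S_1,S_2\subset X$ with the following properties, where $A=e_*[E]$.
\begin{enumerate}[(i)]
\item There is a map $p_0\co X\to E$ such that $p_0\circ e$ is homotopic to the projection and $c_1(X)=p_0^*c_1(L)$ in $H^2(X;\Z)$.
\item We have $A\cdot S_1=A\cdot S_2=0$. There is a compactly supported Hamiltonian isotopy $(\psi_t)_{t\in[0,1]}$ such that $\psi_0=\mathrm{id}$, $\psi_1\circ e=e$, and the loop $\gamma_t=\psi_t\circ e|_E$ satisfies $h(\gamma)=\pm4$.
\item There are a product $\varphi$ of two Dehn twists and a Lagrangian sphere $S_4$ such that $\varphi^n_*A\cdot S_4=2n$ for all $n\in\Z$.
\end{enumerate}
\end{prop}

\subsection{The handlebody}

By Ng's theorem \cite{Ng}, the maximal Thurston--Bennequin number of a non-split alternating link of signature zero is $m-1$, where $m$ is the lowest degree of its Jones polynomial. For the Borromean rings $m=-3$, which gives $-4$. The linking numbers vanish and each component has $\tb\le-1$. So there are Legendrian Borromean rings
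\[
U\cup\Lambda_1\cup\Lambda_2\subset S^3\subset\C^2,\qquad \tb(U)=-2,\quad\tb(\Lambda_1)=\tb(\Lambda_2)=-1 .
\]
By \cite{EF}, $\Lambda_1$ and $\Lambda_2$ are standard Legendrian unknots, and $U$ is a standard unknot stabilized once.

Any two of the components form a trivial link. We can thus choose closed 3--balls $B_i$ and $B_i'$ in $S^3$, for $i=1,2$, containing $\Lambda_i$ in their interiors and such that
\[
B_1\cap B_2=\emptyset,\qquad B_i'\cap U=\emptyset .
\]
For $K\subset S^3$, write $C(K)=\{rx\mid r>0,\ x\in K\}$. The interior of each ball is contactomorphic to the standard $\R^3$ \cite{Eliashberg}. Hence there are properly embedded Lagrangian planes in $\C^2$,
\[
D_i\subset C(\mathrm{int}\,B_i),\qquad D_i'\subset C(\mathrm{int}\,B_i'),
\]
which agree with $C(\Lambda_i)$ outside a compact set. Eliashberg and Polterovich \cite{EP} proved that a Lagrangian plane in $\C^2$ which is flat at infinity is Hamiltonian isotopic to the flat one, with compact support. Equivalently, the standard unknot has a unique Lagrangian disc filling. So there are compactly supported Hamiltonian isotopies whose time-one maps $g_i$ satisfy $g_i(D_i')=D_i$. Fix a round ball $\B\subset\C^2$ which contains in its interior the supports of these isotopies and the non-conical parts of the planes. From now on we regard the link as lying in $\partial\B$.

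Next, write the disc cotangent bundle of the torus as $N_0$ with one 2--handle, where $N_0$ is a ball with two 1--handles and the attaching knot $\Lambda_T$ has $\tb=1$ \cite{Gompf}. In a Darboux ball of $\partial N_0$ away from $\Lambda_T$, place the standard Legendrian closure $O\cup\Lambda_3\cup\Lambda_4$ of the positive braid $\sigma_1^2\sigma_2^4$. Its components are standard unknots, with
\[
\mathrm{lk}(O,\Lambda_3)=1,\qquad\mathrm{lk}(O,\Lambda_4)=0,\qquad\mathrm{lk}(\Lambda_3,\Lambda_4)=2 .
\]
Join $\B$ to $N_0$ by a thin 1--handle, with one foot on $U$ and the other on $\Lambda_T\# O$. Let $\Lambda_0=U\#\Lambda_T\#O$ be the Legendrian connected sum through this handle. We define:
\begin{itemize}
\item $W$, by attaching a thin Weinstein 2--handle to $\B\,\natural\,N_0$ along $\Lambda_0$;
\item $X$, by attaching four more Weinstein 2--handles to $W$, along $\Lambda_1,\dots,\Lambda_4$.
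\end{itemize}
Capping $D_i\cap\B$ with the core of the corresponding handle gives two disjoint Lagrangian spheres $S_1,S_2\subset X$. In the same way $\Lambda_3$ and $\Lambda_4$ give Lagrangian spheres $S_3$ and $S_4$.

\begin{lemm}\label{lemm:W}
For some $c>0$, there is a symplectic embedding $(Z,c\,\omega_1)\to W$ which is a homotopy equivalence.
\end{lemm}

\begin{proof}
After canceling $\B$ against the connecting 1--handle, $W$ is obtained from $N_0$ by attaching a handle along a single stabilization of $\Lambda_T$. It is a disc bundle of Euler number $-1$ over the torus. Its contact boundary is the link of the simple elliptic singularity of degree one, with the canonical contact structure \cite{BO}. This is the contact manifold $\partial Z$.

So there is a domain $W^+$ in the completion of $W$ whose boundary form is a multiple of the connection form. Let $Z^+\supset Z$ be a slightly larger disc bundle. In either $W^+$ or $Z^+$, collapse the Reeb circles of the boundary and rescale. We obtain a closed symplectic manifold $S$ containing a symplectic torus $\Sigma$ of square $1$, which is dual to the symplectic class. It suffices to show that the pair $(S,\Sigma)$ is unique up to symplectomorphism. Indeed, the interiors of $Z^+$ and $W^+$ are then symplectomorphic up to scale, and the Liouville flow shrinks $W^+$ into $W$.

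By adjunction $c_1(S)\cdot\Sigma=1>0$, so $S$ is a blow-up of a rational or ruled surface \cite{Liu,OO}. We have $\chi(S)=0$ and $b_1(S)\le2$, and the intersection form is odd. Hence $S$ is the non-trivial $S^2$--bundle over the torus. Its only classes of square one are $\pm[\Sigma]$, and cohomologous symplectic forms on it are diffeomorphic \cite{LM}. We may therefore assume that $S$ is the ruled surface $\mathbb P(\mathcal V)$, for a stable bundle $\mathcal V\to E$ of rank two and degree $-1$, with a K\"ahler form dual to the ample class of its sections of square one \cite[V.2]{Hartshorne}.

These sections correspond to the line subbundles of $\mathcal V$ of degree $-1$. They form a connected family, parametrized by $\mathrm{Pic}^{-1}(E)$. Now let $J$ be any tame almost complex structure on $S$. The class $[\Sigma]$ has minimal positive area and has degree one over the base, so the space of $J$--holomorphic tori in this class is compact. These tori are embedded by adjunction, and regular by automatic transversality \cite{HLS}. Join a structure for which $\Sigma$ is holomorphic to the integrable one. Following the curves along this path gives a symplectic isotopy from $\Sigma$ to a holomorphic section, and it extends to an ambient Hamiltonian isotopy.
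\end{proof}

\begin{rema}
The three components of the Borromean rings cannot all be standard Legendrian unknots \cite{Mohnke}. One stabilization is needed, and it is exactly what turns $T^*T^2$ into the disc bundle of Euler number $-1$.
\end{rema}

\subsection{The loop of tori}

Let $r_0>0$ be smaller than the distance from the origin to $D_1'\cup D_2'$, and put
\[
\cU=W\setminus\{x\in\B\cap C(B_1'\cup B_2')\mid |x|\ge r_0\}.
\]
The backward Liouville flow preserves $\cU$ and eventually maps $W$ into it. After rescaling $X$, Lemma \ref{lemm:W} thus gives a symplectic embedding $e'\co(Z,\omega_1)\to\cU$, which is a homotopy equivalence to $W$. We set $e=g_1\circ e'$.

The sphere $S_i$ is disjoint from the closure of $g_i(\cU)$. Choose Dehn twists $\tau_i$ along $S_i$, for $i=1,2$, with disjoint supports, such that $\tau_i$ is the identity on $g_i(\cU)$ and is the antipodal involution of $T^*S_i$ near $S_i$. Choose the Thom forms $\beta_i$ supported so close to $S_i$ that
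\begin{equation}\label{eq:signs}
\tau_i^*\beta_i=-\beta_i,\qquad \tau_i^*\beta_j=\beta_j\quad(i\neq j).
\end{equation}
Let $f_t$ be a Hamiltonian isotopy from the identity to $g_2g_1^{-1}$, supported in the interior of $\B$. If $v$ is any map with values in $g_1(\cU)$, put $v_t=f_t\circ v$. Then $\tau_1v_0=v_0$ and $\tau_2v_1=v_1$. Since the twists commute, the four paths
\begin{equation}\label{eq:square}
v_t,\qquad \tau_2\,v_{1-t},\qquad \tau_1\tau_2\,v_t,\qquad \tau_1\,v_{1-t}\qquad(0\le t\le1)
\end{equation}
concatenate to a loop $\gamma(v)$ based at $v$.

\begin{proof}[Proof of Proposition \ref{prop:stein}]
(i) The map $e$ is an isomorphism on $\pi_1$, so the projection $Z\to E$ extends up to homotopy to a map $p_0\co X\to E$. The group $H_2(X;\Z)$ is generated by $A,S_1,\dots,S_4$, and $H^2(X;\Z)$ is torsion free. Both $c_1(X)$ and $p_0^*c_1(L)$ equal $-1$ on $A$ and vanish on the Lagrangian spheres.

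(iii) With suitable orientations, $A\cdot S_3=1$, $A\cdot S_4=0$ and $S_3\cdot S_4=2$. Let $\varphi$ be the Dehn twist along $S_4$ followed by the one along $S_3$. By the Picard--Lefschetz formula, $\varphi_*$ acts on the pair $(x_3,x_4)=(x\cdot S_3,x\cdot S_4)$ by
\[
(x_3,x_4)\longmapsto(-x_3-2x_4,\ 2x_3+3x_4).
\]
It preserves $x_3+x_4$ and adds $2(x_3+x_4)$ to $x_4$. Hence $\varphi^n_*A\cdot S_4=2n$.

(ii) We have $A\cdot S_i=0$ because $g_i\circ e'$ misses $S_i$. Take $v=e$ in \eqref{eq:square}. Each of the four paths is induced by a compactly supported Hamiltonian isotopy, namely a conjugate of $f_t$ or of $f_{1-t}f_1^{-1}$. Composing them gives $\psi_t$, with $\gamma=\gamma(e|_E)$. It remains to compute $h(\gamma)$. The number we shall find is essentially Matsumoto's triple intersection number \cite{Matsumoto}.

Consider the torus made of the cone over $U$ in $\B$, a band in the connecting 1--handle, a punctured torus in $N_0$, and the core of the handle attached along $\Lambda_0$. It is parametrized by a smooth map $v'\co T\to\cU$ which is a homotopy equivalence to $W$. Pushing down by the Liouville flow shows that $v'$ is homotopic in $\cU$ to $e'|_E$, up to a diffeomorphism of $T$. So $h(\gamma)=\pm h(\gamma(v))$ for $v=g_1\circ v'$. By construction $\Delta=v^{-1}(\B)$ is a disc, and $v$ maps $\partial\Delta$ onto $U$.

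Let $F\co T\times[0,1]\to X$ be the homotopy $v_t$. The form $F^*\beta_1$ vanishes near $t=0$, and $F^*\beta_2$ vanishes near $t=1$. Integrating along $t$ gives a primitive $a$ of $F^*\beta_1$ which vanishes near $t=0$. It also vanishes near $(T\setminus\mathrm{int}\,\Delta)\times[0,1]$, where $F$ does not depend on $t$.

Let $r\co\R/4\Z\to[0,1]$ be the map which runs through $[0,1]$ forwards, backwards, forwards and backwards. By \eqref{eq:signs} we have $\gamma(v)^*\beta_i=\epsilon_i\,r^*F^*\beta_i$, where the signs on the four intervals are
\[
\epsilon_1=(+,+,-,-),\qquad\epsilon_2=(+,-,-,+).
\]
The sign $\epsilon_1$ only jumps where $r=0$, so $\epsilon_1r^*a$ is a smooth primitive of $\gamma(v)^*\beta_1$. Since $\epsilon_1\epsilon_2$ is the sign of $r'$, we get
\[
h(\gamma(v))=4\int_{\Delta\times[0,1]}a\wedge F^*\beta_2 .
\]

Now $F$ maps $\Delta\times[0,1]$ into $\B$. The restriction of $\beta_i$ to $\B$ has compact support in $\B\cap C(\mathrm{int}\,B_i)$, a half-open cylinder whose compactly supported cohomology is zero. So $\beta_i=d\alpha_i$ on $\B$, where $\alpha_1$ and $\alpha_2$ have \emph{disjoint supports}. Write $F^*\alpha_1-a=du$ on $\Delta\times[0,1]$. As $\alpha_1\wedge\beta_2=0$, Stokes' theorem gives
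\[
\int_{\Delta\times[0,1]}a\wedge F^*\beta_2=-\int_{\Delta\times[0,1]}du\wedge d(F^*\alpha_2)=\int_{\partial(\Delta\times[0,1])}du\wedge F^*\alpha_2 .
\]
On $\Delta\times\{0\}$ and on $\partial\Delta\times[0,1]$ we have $du=F^*\alpha_1$, so the integrand vanishes there. On $\Delta\times\{1\}$ the form $F^*\alpha_2$ is closed. The integral is therefore
\[
\pm\oint_U u\,\alpha_2,\qquad\text{where } du=\alpha_1|_U .
\]
On the complement in $\partial\B$ of a thin neighborhood of $\Lambda_1\cup\Lambda_2$, the forms $\alpha_1,\alpha_2$ are closed and satisfy $\alpha_1\wedge\alpha_2=0$. Up to sign they are dual to the meridians $m_1,m_2$. So this iterated integral only depends on the homotopy class of $U$ in that complement. For the Borromean rings this class is the commutator of the meridians, on which the integral is
\[
\pm\big(\alpha_1(m_1)\alpha_2(m_2)-\alpha_1(m_2)\alpha_2(m_1)\big)=\pm1 .\qedhere
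\]
\end{proof}

\section{Symplectically aspherical projective surfaces}\label{sec:projective}

Stein domains embed in projective surfaces \cite{LiscaMatic}, and branched covers produce symplectically aspherical manifolds \cite{GompfAspherical}. We combine these two ideas, while keeping track of the map to $E$ and of the canonical class.

\begin{prop}\label{prop:projective}
Let $X$ and $p_0$ be as in Proposition \ref{prop:stein}. There are a smooth projective surface $M$ with a K\"ahler form $\omega$, a map $p\co M\to E$, and a symplectic embedding of a rescaling of $X$ in $M$, such that:
\begin{enumerate}[(i)]
\item the restriction of $p$ to $X$ is homotopic to $p_0$;
\item $[\omega]$ and $c_1(M)$ are pulled back by a map from $M$ to an abelian variety.
\end{enumerate}
In particular $M$ is symplectically aspherical. Moreover, $K_M$ is ample.
\end{prop}

Below, ``$X$ embeds'' means that a rescaling of $X$ embeds symplectically. A rescaling of $X$ embeds in the interior of $X$. By Moser's argument, the property is therefore stable under small exact perturbations of the ambient form. We also need the following standard fact.

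\begin{lemm}\label{lemm:psh}
Let $\phi$ and $\phi'$ be strictly plurisubharmonic functions on a complex manifold $V$, with $\phi'$ exhausting. If $X$ embeds in $(V,i\partial\bar\partial\phi)$, then it embeds in $(V,i\partial\bar\partial\phi')$ by a homotopic embedding.
\end{lemm}

\begin{proof}
Choose $R$ such that $\phi'<R$ on $X$. Let $f$ be convex, with $f=0$ on $(-\infty,R]$ and $f'=1$ on $[R+1,\infty)$. Let $\chi$ have compact support and equal $1$ on $\{\phi'\le R+1\}$. For small $\delta>0$, the function $\delta\chi\phi+f(\phi')$ is strictly plurisubharmonic. It equals $\delta\phi$ near $X$, and differs from $\phi'$ by a constant outside a compact set. Apply Moser's argument to the linear interpolation with $\phi'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:projective}]
\textit{Step 1: an affine surface.} By \cite[Theorem 1.1]{CE}, the completion of $X$ carries a Stein structure $V$ such that $X$ embeds in $V$, for the form given by a strictly plurisubharmonic function, by a homotopy equivalence. Since $H^1(V,\mathcal O)=0$, the map $p_0$ is homotopic to a holomorphic map $p\co V\to E$.

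Let $\mathbb A_1\to E$ be the affine bundle $(L,I_1)$. It is the complement of an ample section in the ruled surface $\mathbb P(\mathcal V)$ above, hence an affine variety. Its canonical bundle is the pull-back of $L^{-1}$. Since $H^1(V,p^*L)=0$, the map $p$ lifts to $\mathbb A_1$. Together with a proper embedding $V\to\C^k$, this realizes $V$ as a closed submanifold of $\mathbb A=\mathbb A_1\times\C^k$. We still write $p$ for the projection $\mathbb A\to E$. By Lemma \ref{lemm:psh}, $X$ embeds in $V$ for the form given by a strictly plurisubharmonic exhaustion of $\mathbb A$.

The normal bundle of $V$ has rank $k$ and first Chern class $p^*c_1(L)-c_1(V)=0$. As $V$ is homotopy equivalent to a 2--complex, this bundle is trivial, and it is holomorphically trivial by the Oka--Grauert principle. By Cartan's Theorem B, there is a holomorphic map $\mathbb A\to\C^k$ which vanishes on $V$ and is a submersion along $V$. Approximate it on a large compact set by a regular map for which $0$ is a regular value. The zero set is a smooth affine surface, and one of its components $M^\circ$ contains a small perturbation of a large compact part of $V$. Thus $X$ embeds in $M^\circ$, with $p|_X\simeq p_0$. By adjunction, $K_{M^\circ}\simeq p^*L^{-1}$ algebraically.

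\textit{Step 2: a compactification.} Let $M_0$ be a smooth projective compactification of $M^\circ$. The map $p$ extends to $M_0$, as does any rational map from a smooth variety to an abelian variety. We have $K_{M_0}=p^*L^{-1}+D_\infty$, for a divisor $D_\infty$ supported in $M_0\setminus M^\circ$. By Goodman's theorem \cite{Goodman}, $M_0\setminus M^\circ$ is the support of an effective ample divisor $H$. Replacing $H$ by a multiple, we may assume that $H$ and $H'=H+D_\infty$ are both effective and very ample. Let $\omega_0$ be a K\"ahler form in $c_1(H)$. On $M^\circ$ it has an exhausting potential, a multiple of $-\log|s_H|^2$. By Lemma \ref{lemm:psh}, $X$ embeds in $(M^\circ,\omega_0)$.

\textit{Step 3: a branched cover.} Complete $s_H$ with two generic sections of $\mathcal O(H)$, and do the same for $H'$. We get finite maps $g,g'\co M_0\to\CP^2$ which send $X$ into $\C^2$. Let $q\co Y\to\CP^2$ be a finite map from an abelian surface. Composing $g$ and $g'$ with projective transformations, we may assume that they send $X$ into a ball over which $q$ is a trivial covering. This is an open condition on the two transformations. By Kleiman's theorem \cite{Kleiman}, we may also assume that $(g,g')$ is transverse to $q\times q$. The fiber product
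\[
M_0\times_{\CP^2\times\CP^2}(Y\times Y)
\]
is then a smooth projective surface. Its projection $\pi$ to $M_0$ is finite and has a section near $X$. Let $M$ be the component containing this section. Since $K_Y$ is trivial, transversality gives
\[
K_M=\pi^*(K_{M_0}+3H+3H')=\pi^*(p^*L^{-1}+2H+4H').
\]
This class is ample. The classes $\pi^*H$ and $\pi^*H'$ are pulled back from $Y\times Y$, so $c_1(M)$ is pulled back from $E\times Y\times Y$. Finally, the class $\pi^*H$ is ample and contains a K\"ahler form $\omega'$. For small $\delta>0$, the K\"ahler form $\omega=(1-\delta)\pi^*\omega_0+\delta\omega'$ is a small exact perturbation of $\omega_0$ near the lift of $X$. So $X$ embeds in $(M,\omega)$.
\end{proof}

\section{Fibrations over the 3--sphere}\label{sec:sphere}

\subsection{A vanishing result}

Let $P\to S^3$ be a smooth bundle with closed connected fiber $Q$. Suppose that the fibers $P_b$ carry a smooth family of symplectic forms $\varpi_b$ and of $\varpi_b$--tame almost complex structures $J_b$. Since $S^3$ is 2--connected, $H_1(Q)=H_1(P)$.

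Fix a point $\infty\in S^3$ and a smooth map $\varrho\co\R^3\to S^3$ which sends the open unit ball diffeomorphically onto $S^3\setminus\{\infty\}$, and the rest to $\infty$. Fix also a trivialization $\varrho^*P\simeq\R^3\times Q$. Let $\cF$ be a component of $\Map(T,Q)$ whose elements induce an \emph{injective} map $\iota\co H_1(T)\to H_1(P)$. We consider
\[
\cM=\big\{(b,\tau,u)\in\R^3\times\HH\times\cF\ \big|\ u\text{ is }(j_\tau,J_{\varrho(b)})\text{--holomorphic}\big\}.
\]
This is a parametrized moduli space in the sense of \cite{Buse,LeOno}.

\begin{prop}\label{prop:vanishing}
Assume that:
\begin{enumerate}[(a)]
\item the classes $[\varpi_b]$ are the restrictions of one class in the subalgebra of $H^*(P)$ generated by $H^1(P)$;
\item for every $\tau$, no $(j_\tau,J_\infty)$--holomorphic map $T\to P_\infty$ induces $\iota$.
\end{enumerate}
Then $\cM$ is compact and $[\cM]=0$ in $H_*(\cF)$.
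\end{prop}

A point of $\cM$ is a torus in $P$ lying over a constant map $T\to S^3$. We deform the constant maps into maps which equal $\infty$ outside at most two tiny discs, as in the scanning construction of \cite{McDuff75}. The discs cannot carry any bubble, for the same reason that Seidel's morphism is trivial.

\begin{proof}
By (a) and Thurston's argument, there is a closed 2--form $\Omega$ on $P$ which restricts to $\varpi_b$ on each fiber. Let $\Pi$ be the projection of $TP$ onto the vertical tangent bundle along its $\Omega$--orthogonal complement. Also by (a), the fibers contain no non-constant holomorphic sphere.

Let $\wp_\tau\co(T,j_\tau)\to\CP^1$ be the Weierstrass function, and view $\CP^1$ as the unit sphere $S^2\subset\R^3$. For $b\in\R^3$ and $t\ge0$, set
\[
F_{b,t,\tau}\co T\to S^3,\qquad F_{b,t,\tau}(z)=\varrho\big(b+t\,\wp_\tau(z)\big).
\]
Through the trivialization, each $u\in\cF$ gives a lift $\tilde u\co T\to P$ of $F_{b,t,\tau}$. Let $\cM_t$ be the set of $(b,\tau,u)$ such that
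\begin{equation}\label{eq:CR}
\Pi\circ d\tilde u\circ j_\tau=J\circ\Pi\circ d\tilde u .
\end{equation}
This is the zero set of a smooth family of Fredholm sections, and $\cM_0=\cM$. On any open set where $F_{b,t,\tau}=\infty$, the equation says that $\tilde u$ is $J_\infty$--holomorphic. By Step \textbf{D}, it suffices to show that the union of the sets $\{t\}\times\cM_t$, over all $t\ge0$, is compact.

\textit{The energy is bounded.} The map $\wp_\tau$ is conformal of degree two. The part of a round sphere which lies in the unit ball has area at most $4\pi$. So the Dirichlet energy of $F=F_{b,t,\tau}$ with respect to $j_\tau$ is bounded independently of $(b,t,\tau)$. Splitting $d\tilde u$ into vertical and horizontal parts, we get for every solution of \eqref{eq:CR}
\[
c\int_T|\Pi\circ d\tilde u|^2\le\int_T\tilde u^*\Omega+C\int_T|dF|^2 ,
\]
with constants $c,C>0$ depending only on the data on $P$. The integral of $\tilde u^*\Omega$ is the same for all $\tilde u$, since these maps are homotopic in $P$. So the Dirichlet energy of $\tilde u\co(T,j_\tau)\to P$ is uniformly bounded.

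\textit{The modulus $\tau$ is bounded.} As $\iota$ is injective, there are closed 1--forms on $P$ whose pull-backs by every $\tilde u$ are cohomologous to $dx$ and $dy$. These pull-backs have bounded $L^2$--norms. The harmonic representatives $dx$ and $dy$ minimize the norm, and their squared norms are $|\tau|^2/\mathrm{Im}\,\tau$ and $1/\mathrm{Im}\,\tau$. So $\tau$ stays in a compact subset of $\HH$.

\textit{The parameter $t$ is bounded.} Suppose that there are solutions with $t_n\to\infty$. The sets $\{x\in S^2\mid |b_n+t_nx|\le1\}$ have diameter at most $2/t_n$. After passing to a subsequence, $\tau_n$ converges to some $\tau$, and these sets are empty or shrink to a point. So there is a set $K\subset T$ of at most two points such that, on each compact subset of $T\setminus K$, the map $\tilde u_n$ is eventually a $J_\infty$--holomorphic map to $P_\infty$. The energy is bounded and no sphere can bubble off, so a subsequence converges on compact subsets of $T\setminus K$. By removal of singularities, the limit extends to a $(j_\tau,J_\infty)$--holomorphic map $T\to P_\infty$. It induces $\iota$, because $H_1(T)$ is generated by loops which avoid $K$. This contradicts (b).

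\textit{Conclusion.} If $|b|\ge t+1$ then $F_{b,t,\tau}\equiv\infty$, and there is no solution by (b). So $(b,t,\tau)$ stays in a compact set. A blow-up of the derivatives of $u$ would produce a non-constant holomorphic sphere in a fiber. The derivatives are thus bounded, and compactness follows from elliptic regularity.
\end{proof}

\subsection{The loops}

Let $X\subset(M,\omega)$ and $p\co M\to E$ be given by Propositions \ref{prop:stein} and \ref{prop:projective}. We identify $Z$ with $e(Z)$ and rescale $\omega$ so that $\omega|_Z=\omega_1$. The forms $\mu_s=\lambda_s-\lambda_1$ extend by zero to $M$. Extend $J_s$ to $M$ by an $\omega$--tame structure which is independent of $s$ outside $Z$. Choose a closed form $\eta$ on $M$, in the class $p^*[\kappa]$, with $\eta|_Z=\kappa$.

We define a family of triples on $M$, parametrized by the solid torus $D\times\R/2\Z$. For $t\in[0,1]$, set
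\[
(\mu,J,\eta)_{s,t}=\psi_{t*}(\mu_s,J_s,\eta).
\]
Since $\psi_1$ is the identity on $Z$, we have $\mu_{s,1}=\mu_s$, and the other two entries at $t=1$ differ from those at $t=0$ only outside $Z$. For $t\in[1,2]$ we keep $\mu_s$, and we bring the other two entries back to their initial values without changing them on $Z$. We do this through structures which are $\omega$--tame outside $Z$, and through cohomologous closed forms.

We have $\mu_{1,t}=0$ for all $t$. After reparametrizing $D$ near $s=1$, the form $\mu$ vanishes near an annulus around $\{1\}\times\R/2\Z$ in the boundary of the solid torus. Attach a 3--dimensional 2--handle along this annulus; the result is a 3--ball $\D$. Extend the family over the handle with $\mu=0$. This is possible because the space of $\omega$--tame structures is contractible, and the space of closed forms in $[\eta]$ is convex.

Let $\Gamma=\{0\}\times\R/2\Z\subset\mathrm{int}\,\D$. For $b=(0,t)\in\Gamma$, let $C_b=\psi_t(E)$, with $\psi_t=\psi_1$ for $t\in[1,2]$. Put $\omega_b=\omega+d\mu_b$. By Lemma \ref{lemm:model}, the family $(\omega_b,J_b,\eta_b)_{b\in\D}$ has the following property.

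\begin{itemize}
\item[$(*)$] For $v\neq0$ we have $\omega_b(v,J_bv)\ge0$. Equality holds exactly when $b\in\Gamma$ and $v$ is tangent to $C_b$, and in that case $\eta_b(v,J_bv)>0$.
\end{itemize}

In particular $\omega_b$ is symplectic for $b\in\partial\D$, and $(\mu_b)_{b\in\partial\D}$ defines a class $\sigma_0\in\pi_2(\cP(X),0)$. For $n\in\Z$, let $\D_n$ be a copy of $\D$ carrying the push-forward of the family by $\varphi^n$, and let $\sigma_n$ be the corresponding class. The tori of $\D_n$ lie in the class $A_n=\varphi^n_*A$. These classes are distinct in $H_2(M)$, by Proposition \ref{prop:stein}(iii). Since $\varphi$ is a product of Dehn twists along spheres, it preserves $[\eta]$. We define
\[
\theta_n=\partial\sigma_n\in\pi_1(\Ham(M,\omega)),
\]
and we let $G$ be the subgroup generated by the $\theta_n$. Note that $\theta_n$ is the conjugate of $\theta_0$ by $\varphi^n$.

\begin{proof}[Proof of Theorems \ref{theo:main} and \ref{theo:products}]
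Let $N$ be either a point or a product of surfaces of genus at least $2$, and let $Q=M\times N$. By Proposition \ref{prop:projective} and Lemma \ref{lemm:moser}(i), we only have to show that the images of the $\theta_n$ in $\pi_1(\Ham(Q))$ are linearly independent. Suppose that a non-trivial finite sum $\sum k_n\theta_n$ vanishes there. Conjugating by a power of $\varphi$, we may assume that $k_0\neq0$.

\textit{Step 1: a fibration over $S^3$.} Take $|k_n|$ copies of $\D_n$, oriented according to the sign of $k_n$. Form their boundary connected sum $\D_+$ along discs on which $\mu=0$, and extend the family over the connecting handles with $\mu=0$. The boundary of $\D_+$ represents $\sum k_n\sigma_n$. Pass to $Q$ by adding $\omega_N$ to $\omega_b$, adding a fixed $\omega_N$--tame structure to $J_b$, and pulling back $\eta_b$.

Let $\D_-$ be another 3--ball, and let $\infty$ be its center. By Lemma \ref{lemm:moser}(ii), we can glue $\D_+\times Q$ to $\D_-\times Q$ so that the forms $\omega_b$ extend over $\D_-$ as the constant form $\omega\oplus\omega_N$. This gives a bundle $P\to S^3$. Extend $J_b$ over $\D_-$ by tame structures, and $\eta_b$ by closed forms in the class $[\eta]$. By $(*)$ and compactness, for small $\varepsilon>0$ the form
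\[
\varpi_b=\omega_b+\varepsilon\eta_b
\]
tames $J_b$ for \emph{every} $b\in S^3$. In particular it is symplectic.

We trivialize $\varrho^*P$ by extending the given trivialization over $\D_+$. Let $\cF$ be the component of $\Map(T,Q)$ which contains $e|_E\times\{\mathrm{pt}\}$. Its elements are injective on $H_1$, as one sees by composing with $p$.

Let us check the hypotheses of Proposition \ref{prop:vanishing}. The classes $[\omega]$, $[\omega_N]$ and $[\eta]$ are sums of products of classes of degree one, and $H^1(P)=H^1(Q)$. This gives (a). It also shows that the $(\omega\oplus\omega_N)$--area of a torus depends only on the map it induces on $H_1$. For a torus inducing $\iota$ this area is $\omega(A)=0$, since $\omega$ is exact on $X$. As $J_\infty$ is tamed by $\omega\oplus\omega_N$, we get (b). Therefore
\begin{equation}\label{eq:zero}
[\cM]=0\quad\text{in }H_*(\cF).
\end{equation}

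\textit{Step 2: the moduli space.} Let $(b,\tau,u)\in\cM$, and identify $b$ with $\varrho(b)$. The map $u$ is non-constant and has zero $\omega_b$--area. By $(*)$, the point $b$ lies on the circle $\Gamma$ of one of the copies of some $\D_n$, the $N$--component of $u$ is constant, and its $M$--component covers $C_b$. So $A$ is a multiple of $A_n$. Since $\eta(A_n)=\eta(A)\neq0$, the covering has degree one and $n=0$. As $u$ induces $\iota$, it follows that $\tau=\tau_0$ and that the $M$--component of $u$ is $\gamma_t$ composed with a translation of $T$, where $b=(0,t)$. Hence $\cM$ consists of $|k_0|$ identical copies of
\[
\Gamma\times T\times N .
\]

The linearized operator at such a point splits into three parts, corresponding to $TE$, $L$ and $TN$.
\begin{itemize}
\item On $TE$, the kernel is given by the translations. The cokernel $H^1(E,TE)$ is exactly covered by the variations of $\tau$.
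\item On $L$, including the variation of $s$, the operator is $(\dot w,\dot s)\mapsto\bar\partial\dot w-\dot s\beta$, by \eqref{eq:affine}. It is an isomorphism, since $H^0(E,L)=0$ and $\beta$ spans $H^1(E,L)$.
\item At a constant map to $y\in N$, the kernel is $T_yN$ and the cokernel is $H^{0,1}(E)\otimes T_yN\simeq T_yN$.
\end{itemize}
The remaining parameter $t$ contributes the tangent direction to $\Gamma$. So the kernels are the tangent spaces of $\cM$, and the bundle of cokernels is the pull-back of $TN$.

\textit{Step 3: the count.} Let $\cF_M$ be the component of $\Map(T,M)$ which contains $e|_E$. By Steps 2 and \textbf{D}, the projection $\cF\to\cF_M$ sends $[\cM]$ to $\pm k_0\,\chi(N)\,[\Gamma\times T]$, where $(t,z)\in\Gamma\times T$ stands for the map $\gamma_t(\,\cdot+z)$.

Let $h\in H^1(\cF_M)$ be the class of Lemma \ref{lemm:hopf}. Let $\xi\in H^2(\cF_M)$ be the pull-back of the orientation class of $E$ by $u\mapsto p(u(0))$. On $\Gamma\times T$, the class $h$ vanishes along $T$ and takes the value $h(\gamma)$ on $\Gamma$, while $\xi$ takes the value $1$ on $T$. By Proposition \ref{prop:stein}(ii),
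\[
\langle h\cup\xi,[\cM]\rangle=\pm k_0\,\chi(N)\,h(\gamma)=\pm4\,k_0\,\chi(N)\neq0 .
\]
This contradicts \eqref{eq:zero}.
\end{proof}

\end{document}
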